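\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\Q{{\mathbf{Q}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\CO{{\mathcal O}}
\newcommand\CP{{\mathcal P}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fp{{\mathfrak p}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Nm{{\mathrm N}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Few sums, many products]{Few sums, many products: the conjecture of Elekes and Ruzsa}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Extending Erd\H{o}s's work on the multiplication table, Elekes and Ruzsa showed that $n$ real numbers with $O(n)$ pairwise sums have at least $cn^2/\log n$ pairwise products. They conjectured that the correct power of the logarithm is $2\log 2-1=0.386\ldots$. This was known for dense subsets of an arithmetic progression of integers.

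We prove the conjecture in full, and for all sets of complex numbers. The exponent is sharp.

We also show that if such a set has only $o(n^2/\log\log n)$ products, then almost all of it lies in a dilate of a number field of bounded degree and polylogarithmic discriminant.
\end{abstract}

\maketitle

\section{Introduction}

In 1960, Erd\H{o}s \cite{Erdos} found the approximate number of different entries in the $n\times n$ multiplication table. For a finite set $A$ of numbers, write $A+A$ and $AA$ for its sets of pairwise sums and products. Erd\H{o}s showed that for $A=\{1,\dots,n\}$,
$$|AA|=\frac{n^2}{(\log n)^{\delta+o(1)}},\qquad \delta=1-\frac{1+\log\log 2}{\log 2}=0.086\ldots,$$
and Ford \cite{Ford} later determined the order of magnitude.

An interval is the simplest set with few sums. It is natural to ask how far its behaviour is shared by all such sets. Elekes and Ruzsa \cite{ER} proved

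\begin{theorem}\label{thm:ER}
Let $K$ be a constant. If $A$ is a set of $n\ge2$ real numbers with $|A+A|\le Kn$, then $|AA|\gg_K n^2/\log n$.
\end{theorem}

One cannot replace $\log n$ by $(\log n)^{\delta+o(1)}$ here. If we delete from $\{1,\dots,n\}$ the $o(n)$ integers with unusually few prime factors, the exponent jumps from $\delta$ to $2\log2-1$. Elekes and Ruzsa conjectured that nothing worse can happen (see \cite{ER} and the introduction of \cite{XZ}).

\begin{conjecture}\label{conj:ER}
If $A$ is a set of $n$ integers with $|A+A|=O(n)$, then $|AA|\ge n^2(\log n)^{1-2\log 2-o(1)}$.
\end{conjecture}

Solymosi \cite{Sol} improved the dependence on $K$ in Theorem \ref{thm:ER}, and Konyagin and Rudnev \cite{KR} extended his bound to complex numbers. Both results lose the same factor $\log n$. The closest work to ours is that of Xu and Zhou \cite{XZ}, who proved Conjecture \ref{conj:ER} when $A$ has positive density in an arithmetic progression of integers. This does not cover all sets with few sums, since these include progressions of higher rank, whose generators can be of any size. As far as we know, the exponent $1$ in Theorem \ref{thm:ER} had not been improved for general sets of integers.

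The purpose of this paper is to prove the conjecture. By a {\it quadruple} we mean a solution $(a,b,c,d)$ of $ab=cd$ in nonzero complex numbers. Let $E(A)$ be the number of quadruples with entries in $A$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|AA|\ge |A'|^4/E(A')\quad\text{for every nonempty } A'\subset A\setminus\{0\}.
\end{equation}

\begin{theorem}\label{main1}
Let $K$ be a constant, and let $A$ be a set of $n$ complex numbers with $|A+A|\le Kn$. Then there is a set $A'\subset A\setminus\{0\}$ of size $(1-o(1))n$ with
$$E(A')\le n^2(\log n)^{2\log 2-1+o(1)}.$$
Consequently,
$$|AA|\ge \frac{n^2}{(\log n)^{2\log 2-1+o(1)}}.$$
\end{theorem}

The exponent is sharp, by the example above. Some restriction on the growth of $K$ is necessary. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} recently used number fields of large degree to construct, for each $\epsilon\in(0,1)$, arbitrarily large real sets with $|A+A|\le n^{1+\epsilon}$ and $|AA|\le n^{2-c\epsilon}$.

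Our second result says that when $K$ is bounded, number fields are the only reason for losing more than a factor $\log\log n$.

\begin{theorem}\label{main2}
Let $A$ be as in Theorem \ref{main1}, and suppose that $|AA|=o(n^2/\log\log n)$. Then there are $\gamma\in\C$ and a number field $F\subset\C$, of degree $O_K(1)$ and discriminant at most $(\log n)^{O_K(1)}$ in absolute value, such that all but $o(n)$ elements of $A$ lie in $\gamma F$.
\end{theorem}

We follow the strategy that Herdade and Vu \cite{HV} used for random walks with different directions. They apply an inverse theorem to place the steps of the walk in a generalized arithmetic progression. They then slice the progression along its longest directions, and use Chang's divisor bound \cite{Chang} on each slice. We use Freiman's theorem as the inverse theorem. Chang's bound loses a factor $n^{o(1)}$, which is too much for the final count. So we use it to show that the relevant part of the progression consists of algebraic integers of polynomial size, and then estimate the slices by a sieve.

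Restricting the number of prime factors goes back to Erd\H{o}s, and is also the basis of \cite{XZ}. The exponential weights that we use for this are standard \cite{HT}. There are two new steps. The first compares the progression with a few stretched copies of itself, and shows that popular ratios are algebraic numbers of small height. The second applies the sieve along each of the two families of lines on the quadric $ab=cd$ in turn. This removes any need for an asymptotic count of quadruples.

The tools are collected in Section \ref{section:lemmas}, and the theorems are proved in Section \ref{section:proof}. Section \ref{section:problems} contains some open problems. Throughout, $n\to\infty$, implied constants and $o(1)$ terms depend only on $K$, and
$$L:=\log\log n.$$

\section{The main lemmas}\label{section:lemmas}

A symmetric generalized arithmetic progression (GAP) of rank $r$ in $\C$ is a set
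$$P=\{x_1a_1+\dots+x_ra_r:\ x_i\in\Z,\ |x_i|\le N_i\},$$
where the $N_i$ are positive integers. It is {\it proper} if these sums are all different. We write $P_t$ for the set obtained on replacing each $N_i$ by $tN_i$. We use Freiman's theorem in the following form; see \cite{Bilu}, \cite[Chapters 3 and 5]{TV} and \cite{TVJohn}.

\begin{theorem}\label{freiman}
A set $A\subset\C$ of size $n$ with $|A+A|\le Kn$ is contained in a proper symmetric GAP of rank $O(1)$ and size $O(n)$.
\end{theorem}

The next result is Chang's \cite{Chang}. It also appears as Theorem 2.2 of \cite{HV}.

\begin{theorem}\label{chang}
Let $P\subset\C$ be a GAP of rank $r$ with all $N_i\le N$, where $N\ge3$. Then every nonzero complex number has at most $N^{C_r/\log\log N}$ representations as a product of two elements of $P$.
\end{theorem}

We also need lattices $\Gamma$ of rank $\ell=O(1)$ with a norm on $\Gamma\otimes\R$. Let $B$ be the unit ball and $\theta_1\le\dots\le\theta_\ell$ the successive minima. Put $D(\Gamma)=\vol(B)/\operatorname{covol}(\Gamma)$, with $D=1$ in rank zero. Sublattices carry the induced norm, quotients carry the quotient norm, and $\Gamma\times\Gamma$ carries the maximum norm.

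\begin{lemma}\label{gon}
\begin{enumerate}
\item[(i)] $D(\Gamma)\asymp\prod\theta_i^{-1}$, and $|\Gamma\cap tB|\asymp\prod\max(1,t/\theta_i)$ for $t>0$. The set $\Gamma\cap2B$ is covered by $O(1)$ translates of $\Gamma\cap B$.
\item[(ii)] If $V$ is a real subspace of dimension $j$ and $t\ge1$, then $\vol(B+t(B\cap V))\asymp t^j\vol(B)$. If $V$ is spanned by lattice vectors, then $D(\Gamma)\asymp D(\Gamma\cap V)\,D(\Gamma/(\Gamma\cap V))$.
\item[(iii)] If $M$ is an invertible linear map with eigenvalues $\alpha_i$, then $\vol(B\cap M^{-1}B)\ll\vol(B)/\prod\max(1,|\alpha_i|)$.
\item[(iv)] Suppose that a shortest nonzero vector $s$ has norm $1/R\le1$. Then $R\gg|\Gamma\cap B|^{1/\ell}$, and $\Gamma\cap B$ is covered by $O(|\Gamma\cap B|/R)$ segments $\{x+js:\ j\in\Z,\ |j|\le2R\}$ with $x\in\Gamma\cap B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Minkowski's second theorem and its standard consequences \cite[Chapter 3]{TV}. For (ii) and (iii), John's theorem lets us assume that $B$ is a Euclidean ball, and then (ii) is clear. In (iii) the volume ratio is $\asymp\prod\min(1,1/s_i)$, where the $s_i$ are the singular values of $M$. Weyl's inequality gives $\prod\max(1,s_i)\ge\prod\max(1,|\alpha_i|)$.

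The bound on $R$ in (iv) follows from (i). Choose a point $x\in\Gamma\cap B$ in each coset of $\Z s$ that meets $B$. The resulting segments cover $\Gamma\cap B$. The sets $\{x+js:0\le j\le R\}$ are disjoint and lie in $2B$, which bounds their number.
\end{proof}

A {\it convex progression} is the image of $\Gamma\cap B$ under a homomorphism $\Gamma\to\C$. By (i), a convex progression $Q$ satisfies $|Q+Q|\ll|Q|$. The following lemma is essentially the argument of Elekes and Ruzsa.

\begin{lemma}\label{ST}
Let $Q$ be a convex progression and $\tau\ge2$. There are $O(|Q|^2/\tau^2)$ numbers $\lambda\ne0$ with $|Q\cap\lambda Q|\ge\tau$.
\end{lemma}

\begin{proof}
Let $G=(Q+Q)\times(Q+Q)$, which contains $Q\times Q$. For each such $\lambda$ and each point of $Q\times Q$, the line through that point with direction $(\lambda,1)$ contains at least $\tau$ points of $G$. No line contains more than $|G|^{1/2}$ points of $G$. By the Szemer\'edi--Trotter theorem in $\C^2$ \cite{Toth,Zahl}, for $2\le u\le|G|^{1/2}$ there are $O(|G|^2/u^3)$ lines with at least $u$ points of $G$. Summing dyadically, the lines with at least $\tau$ points have $O(|Q|^4/\tau^2)$ incidences with $G$. Each $\lambda$ accounts for $|Q|^2$ of them.
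\end{proof}

Now let $F$ be a number field of degree $k=O(1)$, with ring of integers $\CO_F$ and absolute discriminant $\Delta$. A {\it box} is given by a fractional ideal $\fa$ and radii $R_\sigma>0$, one for each embedding $\sigma:F\to\C$, with $R_{\bar\sigma}=R_\sigma$. Its points are the $x\in\fa$ with $|\sigma x|\le R_\sigma$ for all $\sigma$. Its {\it volume} is $\prod_\sigma R_\sigma/\Nm\fa$.

The smallest box containing $x_1,\dots,x_j\in F^\times$ has ideal $(x_1,\dots,x_j)$ and radii $\max_i|\sigma x_i|$. Its volume is the usual projective height $H(x_1:\dots:x_j)$ relative to $F$. The {\it rounded box} of $x_1,\dots,x_j$ is obtained by rounding the radii up to powers of $2$. Put $H(\lambda)=H(1:\lambda)$. This is the Mahler measure of the primitive integer multiple of the characteristic polynomial of $\lambda$ on $F$. Recall that $H(1/x)=H(x)$, $H(xy)\le H(x)H(y)$ and $H(x\pm y)\le2^kH(x)H(y)$.

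\begin{lemma}\label{boxes}
Let $X\ge1$. A box of volume at most $X$ has $O(X\Delta^{-1/2}+X^{1-1/k})$ points. The number of $\lambda\in F^\times$ with $H(\lambda)\le X$ is
$$O\big(X^2(\Delta^{-1/2}+X^{-1/k})(\log2X)^{2k}\big).$$
\end{lemma}

\begin{proof}
Give $\fa$ the norm $\max_\sigma|\sigma x|/R_\sigma$. Nonzero $x\in\fa$ satisfy $\prod|\sigma x|\ge\Nm\fa$, so $\theta_1\ge X^{-1/k}$. If $\theta_k\le1$, the number of points is $\asymp D(\fa)\ll X\Delta^{-1/2}$. Otherwise it is $O(X^{(k-1)/k})$, by Lemma \ref{gon}(i).

If $H(\lambda)\le X$, the rounded box of $1,\lambda$ has volume $O(X)$. Its ideal is $\fb^{-1}$, with $\fb$ integral of norm at most $X$, and its radii lie in $[1,2X]$. There are $O(X(\log2X)^{k-1})$ choices of $\fb$ and $O((\log2X)^k)$ choices of radii.
\end{proof}

\begin{lemma}\label{primes}
Suppose that $\Delta$ and $y\ge3$ are at most $(\log n)^{O(1)}$. Then, uniformly for $x\ge3$,
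$$\sum_{\substack{y<\Nm\fp\le x\\ \Nm\fp\ \mathrm{prime}}}\frac1{\Nm\fp}\ge\log\log x-o(L).$$
\end{lemma}

\begin{proof}
The claim is trivial for $x\le\exp(L^2)$, so suppose that $x$ is larger. Let $\kappa$ be the residue of $\zeta_F$ at $1$. The Brauer--Siegel theorem in fixed degree \cite{Brauer} gives $\kappa\gg_\epsilon\Delta^{-\epsilon}$, so $\kappa\ge(\log n)^{-o(1)}$. By Landau's theorem (see \cite{LTT}), there are $\kappa t+O(\Delta^{O(1)}t^{1-1/k})$ integral ideals of norm at most $t$. The error is $o(\kappa t)$ for $t\ge\sqrt x$. Hence
$$\prod_{\Nm\fp\le x}(1-1/\Nm\fp)^{-1}\ge\sum_{\Nm\fa\le x}1/\Nm\fa\gg\kappa\log x.$$
Now take logarithms. Prime ideals of non-prime norm contribute $O(1)$, and those of norm at most $y$ contribute $O(1+\log\log y)=o(L)$.
\end{proof}

The use of Brauer--Siegel makes the $o(1)$ in Theorem \ref{main1} ineffective in general. For sets of integers only $F=\Q$ occurs, and the lemma is Mertens's theorem.

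Our last tool is the upper bound sieve \cite[Theorem 2.2]{HR}.

\begin{theorem}\label{sieve}
For each prime $p$ with $2k<p\le R$, let a set of $k_p\le k$ residue classes modulo $p$ be given. The number of integers $j$ with $|j|\le2R$ that avoid all these classes is $O_k(R\prod_p(1-k_p/p))$.
\end{theorem}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{section:proof}

Let $P\supset A$ be given by Theorem \ref{freiman}, and let $r$ be its rank. A quadruple has two {\it ratios},
$$\lambda=a/c=d/b\qquad\text{and}\qquad\mu=a/d=c/b.$$
Exchanging $c$ and $d$ exchanges $\lambda$ and $\mu$. Put $\nu(\lambda)=|P\cap\lambda P|$, so that $P$ has at most $\nu(\lambda)^2$ quadruples with first ratio $\lambda$.

In what follows, $\lambda$ and $\mu$ range over quotients of nonzero elements of $P$, so $\nu\ge3$. By Lemma \ref{ST}, the $i$-th largest value of $\nu$ is $O(n/\sqrt i)$. Hence, for $X\ge1$ and any nonempty set $J$ of ratios,
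\begin{equation}\label{levels}
\sum_{\nu(\lambda)\le X}\nu(\lambda)^2\ll n^2\log2X,\qquad\sum_{\lambda\in J}\nu(\lambda)^2\ll n^2\log2|J|.
\end{equation}
In particular $E(P)\ll n^2\log n$. We may always discard $O(n^2L)$ quadruples.

\subsection{An auxiliary progression}

We first approximate $P$ by a progression that has no short sides and stays proper when it is dilated. The rank reduction is of a standard kind; compare \cite{Bilu,TVJohn}.

\begin{lemma}\label{aux}
There are a number $T$ with $\log n\le T\le(\log n)^{O(1)}$, a normed lattice $\Lambda$ of rank $\ell\le r$ with unit ball $B$, and a homomorphism $\phi:\Lambda\to\C$ with the following properties. Write $Q_t=\phi(\Lambda\cap tB)$ and $Y=T^{10r}$.
\begin{enumerate}
\item[(a)] $P$ is covered by at most $T$ translates of $Q_1$.
\item[(b)] $Q_t\subset P_{tT}$ for all $t\ge1$.
\item[(c)] All successive minima of $\Lambda$ are at most $Y^{-2}$.
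\item[(d)] Every nonzero vector of $\ker\phi$ has norm greater than $Y^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $\Lambda=\Z^r$, $Q_t=P_t$ and $T=\log n$. Then (a) and (b) hold.

If (d) fails, choose a primitive $w\in\ker\phi$ of norm at most $Y^2$, and pass to $\Lambda/\Z w$. This can only enlarge $Q_1$. A class of norm at most $t$ has a representative in $\Lambda$ of norm at most $t+Y^2$. So (a) and (b) hold with $2Y^2T$ in place of $T$.

If (c) fails, let $\Lambda'$ consist of the lattice points in the span of vectors realizing the first $\ell-1$ minima. By Lemma \ref{gon}(i), $|\Lambda\cap2B|\ll Y^2|\Lambda'\cap B|$. Hence $B$ meets $O(Y^2)$ cosets of $\Lambda'$, and $\Lambda\cap B$ is covered by $O(Y^2)$ translates of $\Lambda'\cap B$. So (a) and (b) hold for $\Lambda'$, with $O(Y^2T)$ in place of $T$.

Each step lowers the rank, so we stop after at most $r$ steps.
\end{proof}

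Write $Q=Q_1$ and $m=|Q|$, so that $n/T\le m\ll T^rn$. Define
$$\Gamma_\lambda=\{(v,v')\in\Lambda\times\Lambda:\ \phi(v)=\lambda\phi(v')\},\qquad\rho(\lambda)=|Q\cap\lambda Q|.$$
By (d), $\rho(\lambda)$ is the number of points of $\Gamma_\lambda$ of norm at most $1$. The set $P\times P$ is covered by $T^2$ translates of $Q\times Q$. Taking differences inside each translate, we find that
\begin{equation}\label{nurho}
\nu(\lambda)\ll T^2\rho(\lambda).
\end{equation}

\subsection{Regular ratios}

Let $e$ be the rank of $\ker\phi$. Choose independent vectors realizing its successive minima, and let $V_j$ be the real span of the first $j$ of them. Put $V_0=0$ and $V=V_e$. Let $E_\lambda$ be the real span of the points of $\Gamma_\lambda$ of norm at most $1$. We call $\lambda$ {\it regular} if
\begin{enumerate}
\item[(R1)] exactly $\ell$ successive minima of $\Gamma_\lambda$ are at most $1$, and all of these are at most $1/Y$;
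\item[(R2)] $\dim(E_\lambda\cap(V_j\times V_j))\le j$ for $0\le j\le e$.
\end{enumerate}
This is a kind of semistability condition. It is preserved by $\lambda\mapsto1/\lambda$.

\begin{lemma}\label{irregular}
We have $\sum_{\lambda\ \mathrm{irregular}}\nu(\lambda)^2\ll n^2L$.
\end{lemma}

\begin{proof}
By \eqref{nurho} and \eqref{levels}, the ratios with $\rho(\lambda)\le Y^{2\ell}$ contribute $O(n^2L)$. Let $\lambda$ be irregular with $\rho(\lambda)>Y^{2\ell}$. We claim that
\begin{equation}\label{gain}
|Q'\cap\lambda Q'|\ge2\qquad\text{and}\qquad\frac{|Q'\cap\lambda Q'|}{|Q'|}\gg Y\,\frac{\rho(\lambda)}m
\end{equation}
for some $Q'$ in a fixed list of $O(1)$ convex progressions. All the bodies used below lie in $(1+Y)B$, on whose lattice points $\phi$ is injective by (d). So we can count lattice points with Lemma \ref{gon}.

Suppose first that more than $\ell$ minima of $\Gamma_\lambda$ are at most $1$. Take $Q'=Q_Y$. Then $|Q'|\ll Y^\ell m$ and $|Q'\cap\lambda Q'|\gg Y^{\ell+1}\rho(\lambda)$.

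If (R1) fails in any other way, then at most $\ell$ minima are at most $1$, and at most $\ell-1$ are at most $1/Y$. Take $Q'=Q_{Y^{-2}}$. By (c), $|Q'|\ll Y^{-2\ell}m$. In the product of Lemma \ref{gon}(i), a minimum at most $1/Y$ loses a factor at most $Y^2$, and a minimum in $(1/Y,1]$ loses at most $Y$. Hence $|Q'\cap\lambda Q'|\gg Y^{1-2\ell}\rho(\lambda)\gg Y$.

Finally, suppose that (R1) holds and (R2) fails for $j$. Put $B_j=B+Y(B\cap V_j)$ and $Q'=\phi(\Lambda\cap B_j)$. The lattices $\Lambda$ and $\Gamma_\lambda\cap E_\lambda$ have all minima at most $1$, so their point counts in larger bodies are comparable to volumes. Lemma \ref{gon}(ii) gives $|Q'|\ll Y^jm$. Applied inside $E_\lambda$ to the subspace $E_\lambda\cap(V_j\times V_j)$, it gives $|Q'\cap\lambda Q'|\gg Y^{j+1}\rho(\lambda)$. This proves \eqref{gain}.

By \eqref{gain} and Lemma \ref{ST}, only $O(m^2/(Y\tau)^2)$ of these ratios have $\tau\le\rho(\lambda)<2\tau$. Summing over dyadic $\tau$ and using \eqref{nurho}, their contribution is $O(T^4m^2Y^{-2}\log m)=O(n^2)$.
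\end{proof}

Let $U\subset\C$ be the $\Q$-span of $\phi(\Lambda)$. It is nonzero, of dimension $\ell-e$. Then
$$F:=\{x\in\C:\ xU\subset U\}$$
is a number field of degree $k\le r$. From now on, $H$ and $\Delta$ refer to this field.

\begin{lemma}\label{regular}
Let $\lambda$ be regular. Then $\lambda\in F$ and $\rho(\lambda)\ll m/H(\lambda)$. Moreover, $U$ is spanned by the numbers $\phi(v)$, where $(v,v')\in\Gamma_\lambda$ has norm at most $1/Y$.
\end{lemma}

\begin{proof}
Put $\Gamma=\Gamma_\lambda\cap E_\lambda$, which has rank $\ell$, and $\Gamma_0=\Gamma\cap(V\times V)$, which has rank at most $e$ by (R2). Identify $\bar\Lambda=\Lambda/\ker\phi$ with $\phi(\Lambda)$, and let $\bar B$ be its unit ball.

The map $\phi\times\phi$ identifies $\Gamma/\Gamma_0$ with $\{(\lambda u,u):u\in\Lambda_1\}$ for some subgroup $\Lambda_1$ of $\bar\Lambda$. The rank of $\Lambda_1$ is at least $\ell-e$, which is the rank of $\bar\Lambda$. So $\Lambda_1$ has finite index $I$, and $\Gamma_0$ has rank exactly $e$. It follows that $\lambda U=U$, so $\lambda\in F$. Together with (R1), this also gives the last assertion.

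A vector of $\ker\phi$ shorter than $\theta_j(\ker\phi)$ lies in $V_{j-1}$. So (R2) gives $\theta_j(\Gamma_0)\ge\theta_j(\ker\phi)$ for every $j$, and therefore $D(\Gamma_0)\ll D(\ker\phi)$.

Let $M$ be multiplication by $\lambda$ on $\bar\Lambda\otimes\R$, with eigenvalues $\alpha_i$. In the coordinate $u$, the unit ball of $\Gamma/\Gamma_0$ lies in $\bar B\cap M^{-1}\bar B$. By Lemma \ref{gon}(iii),
$$D(\Gamma/\Gamma_0)\ll\frac{D(\bar\Lambda)}{I\prod\max(1,|\alpha_i|)}.$$
Write a basis of $\Lambda_1$ as an integer matrix $Z$ with respect to a basis of $\bar\Lambda$. Then $MZ$ is also an integer matrix, so $I\det(X-M)=\pm\det(XZ-MZ)$ is an integer polynomial in $X$. It is a constant times a power of the characteristic polynomial of $\lambda$ on $F$. Its Mahler measure $I\prod\max(1,|\alpha_i|)$ is therefore at least $H(\lambda)$. By Lemma \ref{gon}(i) and (ii),
$$\rho(\lambda)\asymp D(\Gamma)\asymp D(\Gamma_0)D(\Gamma/\Gamma_0)\ll\frac{D(\ker\phi)D(\bar\Lambda)}{H(\lambda)}\asymp\frac m{H(\lambda)}.\q\qedhere$$
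\end{proof}

\subsection{Passing to a number field}

Call a quadruple regular if both of its ratios are regular. Multiplying $A$, $P$ and $\phi$ by the same nonzero number changes none of the notions above.

\begin{proposition}\label{structure}
Either $E(P)\ll n^2L$, or $\Delta\le Y^2$ and the following holds after such a multiplication. There is a sublattice $W\subset\Z^r$ such that the set $P^*$ of elements of $P$ with coordinate vector in $W$ has these properties.
\begin{enumerate}
\item[(i)] $P^*\subset\CO_F$, and all conjugates of its elements have modulus at most $n^{O(1)}$.
\item[(ii)] $|P^*|\ge\sqrt n$.
\item[(iii)] All but $O(n^2L)$ quadruples in $P$ are regular and have their entries in $P^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{irregular}, only $O(n^2L)$ quadruples are irregular. For regular $\lambda$, Lemma \ref{regular} and \eqref{nurho} give
\begin{equation}\label{height}
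\nu(\lambda)\ll T^{r+2}n/H(\lambda),\qquad\text{and so}\qquad H(\lambda)\le n^{1+o(1)}.
\end{equation}

Suppose that $\Delta>Y^2$. There are $Y^{O(1)}$ ratios in $F$ of height at most $Y^k$, and by \eqref{levels} they contribute $O(n^2L)$. By \eqref{height} and Lemma \ref{boxes}, each dyadic range of larger heights contributes $O(T^{2r+4}n^2Y^{-1}(\log n)^{2k})$. There are $O(\log n)$ ranges, so their total is $O(n^2)$. Thus $E(P)\ll n^2L$. From now on we assume that $\Delta\le Y^2$.

Call $a\in P$ {\it rich} if it is the first entry of at least $n^{3/4}$ regular quadruples in $P$. The symmetries of $ab=cd$ preserve regularity. So all but $O(n^{7/4})$ regular quadruples have four rich entries, and we may assume that rich elements exist.

For rich $a$, let $X_a$ be the set of second entries $b$ of these quadruples. By Theorem \ref{chang}, the pair $(a,b)$ leaves $n^{o(1)}$ choices for $(c,d)$. Hence $|X_a|\ge n^{3/4-o(1)}$. Each $b\in X_a$ has $b/a=1/(\lambda\mu)\in F$, of height at most $n^{2+o(1)}$.

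If $a$ and $a'$ are rich, then $|X_a||X_{a'}|>|P+P|$. So there are $b_1,b_2\in X_a$ and $b_1',b_2'\in X_{a'}$ with $b_1-b_2=b_2'-b_1'\ne0$. Therefore
$$\frac a{a'}=\frac{b_2'/a'-b_1'/a'}{b_1/a-b_2/a}$$
lies in $F$ and has height $n^{O(1)}$.

Let $W$ be the set of integer points in the span of the coordinate vectors of the rich elements. Choose rich elements $z_1,\dots,z_j$ whose coordinate vectors form a basis of this span. All coordinates are $O(n)$. By Cramer's rule, there is a positive integer $q_0\le n^{O(1)}$ such that each element of $q_0P^*$ is an integer combination of $z_1,\dots,z_j$ with coefficients of size $n^{O(1)}$. Each $z_i/z_1$ has conjugates of size $n^{O(1)}$, and becomes an algebraic integer when multiplied by a positive integer $q_i\le n^{O(1)}$. Multiplying by $q_0q_1\cdots q_j/z_1$ gives (i).

Since $P^*$ contains all rich elements, (iii) holds. If (ii) fails, then $E(P^*)\le n^{3/2}$, and so $E(P)\ll n^2L$.
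\end{proof}

\subsection{Proof of Theorem \ref{main2}}

By \eqref{CS}, the hypothesis excludes $E(P)\ll n^2L$. So the second alternative of Proposition \ref{structure} holds. The set $A_0=A\setminus P^*$ has $E(A_0)\ll n^2L$, and \eqref{CS} gives $|A_0|^4\ll n^2L|AA|=o(n^4)$. The other elements of $A$ lie in $F$ after our rescaling, and $\Delta\le Y^2=(\log n)^{O(1)}$. \qed

\medskip
We turn to Theorem \ref{main1}. If $E(P)\ll n^2L$, we take $A'=A\setminus\{0\}$. So assume the second alternative of Proposition \ref{structure}, and put
$$S_\lambda=\{a\in P^*:\ a/\lambda\in P^*\}.$$
Note that $|S_\lambda|\le\nu(\lambda)$. The quadruples in $P^*$ with first ratio $\lambda$ correspond to pairs $(a,d)$ of nonzero elements of $S_\lambda$. Those with second ratio $\mu$ correspond to pairs $(a,c)$ of nonzero elements of $S_\mu$. These are the two families of lines on the quadric.

\subsection{One of the two lines is long}

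\begin{lemma}\label{long}
There are $O(n^2)$ regular quadruples in $P^*$ for which $|S_\lambda|$ and $|S_\mu|$ are both at most $n^{1/10}$.
\end{lemma}

\begin{proof}
By \eqref{height}, the rounded boxes of $a,c$ and of $d,b$ have volume at most $n^{1+o(1)}$. Call a box {\it full} if it contains at least $n^{4/5}$ elements of $P^*$.

Given $a$, there are $n^{o(1)}$ possibilities for the rounded box of $a,c$. Indeed, its ideal divides $(a)$, which has norm $n^{O(1)}$, and its radii are powers of $2$ between $n^{-O(1)}$ and $n^{O(1)}$. So at most $n^{9/5+o(1)}$ pairs $(a,c)$ have a box that is not full. Each such pair extends to at most $n^{1/10}$ of our quadruples. The same holds for $(d,b)$. After discarding $n^{19/10+o(1)}$ quadruples, we may assume that both boxes are full.

Let $X$ and $X'$ be the sets of elements of $P^*$ in the two boxes. Some number has at least $|X||X'|/|P+P|\gg n^{3/5}$ representations in $X+X'$. Hence $X-X$ and $X'-X'$ have $\gg n^{3/5}$ common elements.

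The intersection of the two boxes is the box with the intersection of the ideals and the smaller radii. With its radii doubled, it contains these common elements. By Lemma \ref{boxes}, its volume is $\gg n^{3/5}$. The union of the two boxes lies in the box with the sum of the ideals and the larger radii. The product of the volumes of these two new boxes equals the product of the original volumes. Therefore
$$H(\lambda)H(\mu)=H(1:\lambda^{-1}:\mu^{-1}:\lambda^{-1}\mu^{-1})=H(a:c:d:b)\le n^{7/5+o(1)}.$$
So one ratio has height at most $n^{7/10+o(1)}$. By Lemma \ref{boxes} there are at most $n^{7/5+o(1)}$ such ratios, and each belongs to $O(n^{1/5})$ of our quadruples.
\end{proof}

\subsection{Typical elements}

Give $W$ the norm $\max|x_i|/N_i$. Let $s_0\in P^*$ be the image of a shortest nonzero vector, and let $1/R_0$ be the norm of that vector. By Lemma \ref{gon}(iv), $R_0\gg n^{1/(2r)}$.

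List the prime ideals of $F$ that do not divide $s_0$ and have prime norm in $(Y^2,n^{1/(10r)}]$, in order of increasing norm. Let $\CP$ be the longest initial segment of this list with $\sum1/\Nm\fp\le L$. These primes are unramified, since $\Delta\le Y^2$. We shall use the following remark repeatedly. A nonzero algebraic integer of norm $n^{O(1)}$ has $O(\log n)$ prime ideal factors, so those of norm greater than $Y^2$ contribute $o(1)$ to $\sum1/\Nm\fp$. Thus Lemma \ref{primes} gives
\begin{equation}\label{mertens}
\sum_{\fp\in\CP,\ \Nm\fp\le x}\frac1{\Nm\fp}\ge\log\log x-o(L)\qquad(3\le x\le n^2).
\end{equation}

For nonzero $a\in P^*$, put $\Omega(a)=\sum_{\fp\in\CP}v_\fp(a)$. Call $a$ {\it typical} if $\Omega(a)\le L+L^{2/3}$.

\begin{lemma}\label{typical}
All but $o(n)$ elements of $P^*$ are typical.
\end{lemma}

\begin{proof}
Cover $P^*$ by $O(n/R_0)$ segments $\{x+js_0:|j|\le2R_0\}$, using Lemma \ref{gon}(iv). Choose $j$ uniformly on one of them. If $\fp\in\CP$ has norm $p$, then $\fp$ divides $x+js_0$ for one class of $j$ modulo $p$, and $\fp^2$ does so for one class modulo $p^2$. Hence the probability of divisibility by the square of some $\fp\in\CP$ is $o(1)$.

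For primes of different norms, the divisibility events are pairwise independent up to errors $O(1/R_0)$. These errors are negligible, as $|\CP|^2\ll n^{1/(5r)}$. At most $k$ primes have the same norm. So the number of $\fp\in\CP$ dividing $x+js_0$ has mean at most $L+o(1)$ and variance $O(L)$. Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Sieving along a line}

\begin{lemma}\label{line}
Let $\lambda$ be regular, with $S_\lambda\ne\{0\}$. There is a set $\CP_\lambda\subset\CP$, with $v_\fp(\lambda)=0$ for all $\fp\in\CP_\lambda$, for which the following hold.
\begin{enumerate}
\item[(i)] Only $O(|S_\lambda|^2/Y^2)$ pairs of elements of $S_\lambda$ have a common factor in $\CP_\lambda$.
\item[(ii)] If $\omega_\lambda(a)$ is the number of primes in $\CP_\lambda$ that divide $a$, then
$$\sum_{a\in S_\lambda}2^{-\omega_\lambda(a)}\le\frac{|S_\lambda|}{(\log|S_\lambda|)^{1/2}}(\log n)^{o(1)}+O\Big(\frac{T^2\rho(\lambda)}Y\Big).$$
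\end{enumerate}
\end{lemma}

\begin{proof}
Consider the lattice of pairs in $W\times W$ whose images in $\C$ have the form $(a,a/\lambda)$. Its rank is at most $2r$. Since $P$ is proper, its points of norm at most $1$ correspond bijectively to $S_\lambda$. Let a shortest nonzero vector have norm $1/R$ and image $(s,s/\lambda)$. Both $s$ and $s/\lambda$ are nonzero elements of $P^*$, and
$$|S_\lambda|^{1/(2r)}\ll R\ll n.$$
By Lemma \ref{gon}(iv), $S_\lambda$ is covered by $O(|S_\lambda|/R)$ segments $\{x+js:|j|\le2R\}$ with $x\in S_\lambda$.

Let $\CP_\lambda$ consist of the primes in $\CP$ of norm at most $R$ that divide neither $s$ nor $s/\lambda$. Each of them divides $O(|S_\lambda|/\Nm\fp)$ elements of $S_\lambda$. Since $\sum_{\fp\in\CP}\Nm\fp^{-2}\ll Y^{-2}$, this proves (i).

For (ii), we first remove those $a\in S_\lambda$ that lie in $sF'$ for a proper subfield $F'$ of $F$. There are $O(1)$ subfields; fix one. Taking differences as in \eqref{nurho}, the number of such $a$ is at most $T^2|G|$, where
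$$G=\{(v,v')\in\Gamma_\lambda\cap(2B\times2B):\ \phi(v)\in sF'\}.$$
The space $U$ is a nonzero vector space over $F$, so it is not contained in $sF'$. By Lemma \ref{regular}, there is $(w,w')\in\Gamma_\lambda$ of norm at most $1/Y$ with $\phi(w)\notin sF'$. The translates $G+j(w,w')$ with $0\le j\le Y$ are disjoint and lie in $3B\times3B$. So $|G|\ll\rho(\lambda)/Y$, which gives the error term in (ii).

The remaining elements lie on segments for which $x/s$ generates $F$. Fix such a segment. Let $f\in\Z[X]$ be the minimal polynomial of $x/s$, whose coefficients are of size $n^{O(1)}$. A prime $\fp\in\CP_\lambda$ of norm $p$ divides $x+js$ for exactly one class of $j$ modulo $p$.

Suppose that two primes of norm $p$ give the same class. The corresponding embeddings $F\to\Q_p$ send $x/s$ to two different roots of $f$ in $\Z_p$ that are congruent modulo $p$. Then $p$ divides the discriminant of $f$, a nonzero integer of size $n^{O(1)}$. Discard all primes of such norms, and call the remaining set $\CP'$. If $R$ is bounded, (ii) is trivial. Otherwise \eqref{mertens} gives
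$$\sum_{\fp\in\CP'}1/\Nm\fp\ge\log\log|S_\lambda|-o(L).$$

Now keep each prime of $\CP'$ independently with probability $1/2$. Then $2^{-\omega_\lambda(a)}$ is at most the probability that no kept prime divides $a$. Different kept primes of the same norm exclude different classes of $j$. By Theorem \ref{sieve}, followed by averaging over the choice of primes,
$$\sum_{|j|\le2R}2^{-\omega_\lambda(x+js)}\ll R\prod_{\fp\in\CP'}\frac{1+e^{-1/\Nm\fp}}2\ll R\exp\Big(-\frac12\sum_{\fp\in\CP'}\frac1{\Nm\fp}\Big).$$
Summing over the segments proves (ii).
\end{proof}

The error terms will be harmless. Regular ratios have $\rho(\lambda)\ge2$, so Lemma \ref{ST} gives
\begin{equation}\label{error}
\sum_{\lambda\ \mathrm{regular}}\Big(\frac{T^2\rho(\lambda)}Y\Big)^2\ll\frac{T^4m^2\log m}{Y^2}\ll\frac{n^2}{\log n}.
\end{equation}

\subsection{Proof of Theorem \ref{main1}}

Obtain $A'$ from $A$ by deleting $0$ and the elements of $P^*$ that are not typical. By Lemma \ref{typical}, $|A'|=(1-o(1))n$.

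Let $\mathcal N$ be the number of quadruples with typical entries in $P^*$ for which $\lambda$ is regular and $|S_\lambda|>n^{1/10}$. By Proposition \ref{structure}, Lemma \ref{long} and the symmetry between $\lambda$ and $\mu$,
\begin{equation}\label{reduce}
E(A')\le2\mathcal N+O(n^2L).
\end{equation}

Define
$$g(a,c)=\sum_{\fp\in\CP}\min(v_\fp(a),v_\fp(c)),\qquad h(\lambda)=\sum_{\fp\in\CP}|v_\fp(\lambda)|.$$
For every quadruple in $P^*$,
$$\Omega(a)+\Omega(c)=2g(a,c)+h(\lambda),\qquad\Omega(d)+\Omega(b)=2g(d,b)+h(\lambda).$$
If the entries are typical, it follows that $g(a,c)+g(d,b)+h(\lambda)\le2L+2L^{2/3}$. Since $4^L=(\log n)^{2\log2}$, we obtain
$$\mathcal N\le(\log n)^{2\log2+o(1)}\sum_{\substack{\lambda\ \mathrm{regular}\\|S_\lambda|>n^{1/10}}}2^{-h(\lambda)}\Big(\sum_{a\in S_\lambda\setminus\{0\}}2^{-g(a,a/\lambda)}\Big)^2.$$

We first sieve along the lines on which $\lambda$ is constant. As $v_\fp(\lambda)=0$ on $\CP_\lambda$, we have $g(a,a/\lambda)\ge\omega_\lambda(a)$. Also $\log|S_\lambda|\gg\log n$ in the sum above. So Lemma \ref{line}(ii) and \eqref{error} give
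\begin{equation}\label{first}
\mathcal N\le(\log n)^{2\log2-1+o(1)}(\Sigma+n^2),\quad\text{where}\quad\Sigma=\sum_\lambda2^{-h(\lambda)}(|S_\lambda|-1)^2.
\end{equation}
Here the last sum runs over all quotients of nonzero elements of $P^*$.

The quantity $\Sigma$ is the sum of $2^{-h(a/c)}$ over {\it all} quadruples in $P^*$. We can therefore group it by the other ratio:
$$\Sigma=\sum_\mu\ \sum_{a,c\in S_\mu\setminus\{0\}}2^{-h(a/c)}.$$
The irregular $\mu$ contribute $O(n^2L)$, by Lemma \ref{irregular}. Let $\mu$ be regular. If $a$ and $c$ have no common factor in $\CP_\mu$, then $h(a/c)\ge\omega_\mu(a)+\omega_\mu(c)$. By both parts of Lemma \ref{line}, the inner sum is at most
$$\frac{|S_\mu|^2}{\log|S_\mu|}(\log n)^{o(1)}+O\Big(\Big(\frac{T^2\rho(\mu)}Y\Big)^2\Big).$$
By Lemma \ref{ST}, only $O(n^2/4^j)$ ratios have $|S_\mu|\ge2^j$. Hence
$$\sum_\mu\frac{|S_\mu|^2}{\log|S_\mu|}\ll n^2\sum_{1\le j\ll\log n}\frac1j\ll n^2L.$$
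With \eqref{error}, this shows that $\Sigma\le n^2(\log n)^{o(1)}$. Now \eqref{first} and \eqref{reduce} give the bound on $E(A')$, and \eqref{CS} gives the bound on $|AA|$. \qed

\subsection{Sharpness}

We recall the example from the introduction. Here $\Omega$ counts all prime factors of an integer, with multiplicity. Let $A$ be the set of positive integers $a\le n$ with $\Omega(a)\ge L-L^{2/3}$. By the Hardy--Ramanujan theorem, $|A|=(1-o(1))n$. Also $|A+A|\le2n$.

Every element of $AA$ is at most $n^2$ and has at least $2L-2L^{2/3}$ prime factors. For fixed $z\in(1,2)$, the standard estimate $\sum_{u\le x}z^{\Omega(u)}\ll_zx(\log x)^{z-1}$ (see \cite{HT}) gives
$$|AA|\le z^{-2L+2L^{2/3}}\sum_{u\le n^2}z^{\Omega(u)}\le n^2(\log n)^{z-1-2\log z+o(1)}.$$
Letting $z$ tend to $2$, we get $|AA|\le n^2(\log n)^{1-2\log2+o(1)}$.

\section{New problems on product sets}\label{section:problems}

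For a full arithmetic progression of integers, Xu and Zhou \cite{XZ} proved the stronger bound with Erd\H{o}s's exponent $\delta$. We expect the same in every rank.

\begin{conjecture}
If $P\subset\C$ is a GAP of bounded rank and size $n$, then $|PP|\ge n^2(\log n)^{-\delta-o(1)}$.
\end{conjecture}

Our proof does not give this. The exponent $\delta$ comes from a sparse set of elements with few prime factors, and for such a set one cannot afford to discard $O(n^2L)$ quadruples.

For products of $t$ elements, the example above suggests the following.

\begin{conjecture}
Let $t\ge3$ be fixed, and let $A$ be a set of $n$ complex numbers with $|A+A|=O(n)$. Then there are at least $n^t(\log n)^{-(t\log t-t+1)-o(1)}$ products of $t$ elements of $A$.
\end{conjecture}

Finally, it would be interesting to know whether Theorem \ref{main1} holds uniformly in $K$, with the loss of a factor $K^{O(1)}$. By \cite{Sol,KR}, only the range $K\le\log n$ needs to be considered.

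\end{document}
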